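# The exact $L^p$ ranges for square roots and Riesz transforms of complex elliptic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L=-\operatorname{div}A\nabla$ have bounded measurable complex coefficients. We determine the exact range of $p$ for which $\|L^{1/2}f\|_p\lesssim\|\nabla f\|_p$. It is an open interval, its upper endpoint is always $p_+(L)$, and it can be strictly larger than the range found by Auscher. We also prove that the $L^p$ bounds for the semigroup, its gradient, the functional calculus and the square functions fail at their critical exponents, whenever these lie in $(1,\infty)$. At $p=1$, the Riesz transform is of weak type if and only if the semigroup is bounded on $L^1$.

## 1. Introduction

Let $A:\mathbb R^n\to\mathbb C^{n\times n}$ be measurable, with $|A|\le\Lambda$ and $\operatorname{Re}A\xi\cdot\bar\xi\ge\lambda|\xi|^2$ for some $\lambda>0$. Put $L=-\operatorname{div}A\nabla$ and $S_t=e^{-tL}$. We write $p_*=np/(n+p)$ and $\gamma=n|1/p-1/2|$.

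Let $(p_-,p_+)$ be the interior of the interval of $p\in[1,\infty]$ for which $(S_t)_{t>0}$ is uniformly bounded on $L^p$. Define $(q_-,q_+)$ in the same way for $(\sqrt t\,\nabla S_t)_{t>0}$. We study the inequalities
$$\|\nabla L^{-1/2}f\|_p\lesssim\|f\|_p\qquad(f\in L^2\cap L^p),\tag{$R_p$}$$
$$\|L^{1/2}f\|_p\lesssim\|\nabla f\|_p\qquad(f\in C_c^\infty).\tag{$RR_p$}$$
The operators are given by the improper $L^2$ integrals
$$\nabla L^{-1/2}f=\frac1{\sqrt\pi}\int_0^\infty\sqrt t\,\nabla S_tf\,\frac{dt}t,\qquad L^{1/2}f=\frac1{\sqrt\pi}\int_0^\infty\sqrt t\,LS_tf\,\frac{dt}t.\tag{1.1}$$
We also use the square functions
$$g_Lf=\Big(\int_0^\infty|L^{1/2}S_tf|^2dt\Big)^{1/2},\qquad G_Lf=\Big(\int_0^\infty|\nabla S_tf|^2dt\Big)^{1/2}.$$

### Known results

The Kato estimate $\|L^{1/2}f\|_2\simeq\|\nabla f\|_2$ is proved in [AHLMT]. We use it together with the following results from Auscher's memoir [A]. Section numbers refer to the arXiv version.

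* **(K1)** We have $q_-=p_-<2<q_+$ and $p_+(L)=p_-(L^*)'$. If $q_+<\infty$, then $q_+<p_+$. If $n=1$, then $q_+=\infty$. If $n\ge3$, then $p_-<2n/(n+2)$. (§4)
* **(K2)** For $1<p<\infty$, $(R_p)$ holds if and only if $q_-<p<q_+$. For $p>2$ and $n\ge2$, this is equivalent to the $L^p$ boundedness of $\nabla L^{-1}\operatorname{div}$. (§§5.1, 5.3, 5.5)
* **(K3)** $(RR_p)$ holds if $\max(1,(p_-)_*)<p<p_+$. (§5.2)
* **(K4)** The $H^\infty$ calculus of $L$, on each sector larger than its numerical sector, and $g_L$ are bounded on $L^p$ for $p_-<p<p_+$. So is $G_L$ for $q_-<p<q_+$. (§§6.1, 7.1)
* **(K5)** For $1\le p<2$, the off-diagonal estimate in Theorem 2(i)(d) below implies that $\nabla L^{-1/2}$ is of weak type $(p,p)$. (§5.1.1, after [BK, HM])

Hofmann, Mayboroda and McIntosh [HMM] showed that for $n\ge3$ the number $p_-(L)$ can be arbitrarily close to $2n/(n+2)$. They, and later Auscher and Egert [AE], extended the theory to Hardy spaces. In both works the range (K3) remains a sufficient condition for $(RR_p)$. The necessary conditions in [A, §6.4] assume much more, namely the same inequality for all $L^{1/2}\varphi(L)$ with $\varphi\in H^\infty$, and they do not decide the endpoints.

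The passage from $L^p$ bounds to off-diagonal estimates loses an arbitrarily small amount in the exponent, both in [A] and in recent work such as [Be, BE]. The question whether this loss is necessary is left open in [A, §4.1], with emphasis on $p=1$. As a result, the ranges for the semigroup, its gradient, the calculus and the square functions are determined there only up to endpoints.

There are loss-free results for self-adjoint operators: see [CS] for Gaussian bounds and, in the Markovian case, [Sh, CJKS] for gradient estimates with $p>2$. Weak type $(1,1)$ estimates are also the subject of the recent preprint [Ou], whose full text I have not seen. Concerning weak type $(1,1)$ of the Riesz transform, my claim of novelty is for the necessary condition.

### New results

For $1\le p<2$ and $m\in\{0,1\}$, consider the condition
$$\|S_tf\|_2\le Ct^{-\gamma/2}\big(\|f\|_p+m\sqrt t\,\|\nabla f\|_p\big)\qquad(t>0,\ f\in C_c^\infty).\tag{$H_{m,p}$}$$
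It extends by density to $W^{m,p}\cap L^2$. Define
$$r_-(L)=\inf\{p\in[1,2):(H_{1,p})\text{ holds}\}.$$

**Theorem 1.** *Let $1<p<\infty$.*

*(i) The following are equivalent:*
* *$(RR_p)$ holds;*
* *$\sup_{t>0}\|\sqrt t\,LS_tf\|_p\lesssim\|\nabla f\|_p$ for $f\in C_c^\infty$;*
* *$r_-(L)<p<p_+(L)$.*

*(ii) The following are equivalent:*
* *$\nabla L^{-1/2}$ is bounded from $L^{p,r}$ to $L^{p,s}$ for some $r,s\in[1,\infty]$ with $(r,s)\ne(1,\infty)$;*
* *$(\sqrt t\,\nabla S_t)_{t>0}$ is uniformly bounded on $L^p$;*
* *$G_L$ is bounded on $L^p$;*
* *$q_-(L)<p<q_+(L)$.*

*(iii) The following are equivalent:*
* *$(S_t)_{t>0}$ is uniformly bounded on $L^p$;*
* *the $H^\infty$ calculus in (K4) is bounded on $L^p$;*
* *$g_L$ is bounded on $L^p$;*
* *$p_-(L)<p<p_+(L)$.*

Thus each integral in (1.1) satisfies its $L^p$ estimate exactly when its integrand does so uniformly in $t$, for the same $p$. For $p>2$, the inequality $(RR_p)$ for $L$ is equivalent to $(R_{p'})$ for $L^*$. The Riesz transform is never of weak type at an endpoint $q_\pm\in(1,\infty)$.

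The next theorem includes $p=1$.

**Theorem 2.** *Let $1\le p<2$.*

*(i) The following are equivalent:*

* *(a) $(H_{0,p})$ holds;*
* *(b) $(S_t)$ is uniformly bounded on $L^p$;*
* *(c) $(\sqrt t\,\nabla S_t)$ is uniformly bounded on $L^p$;*
* *(d) $\|S_tf\|_{L^2(F)}\le Ct^{-\gamma/2}e^{-c\,d(E,F)^2/t}\|f\|_p$ for closed sets $E,F$ and $f\in L^p\cap L^2$ supported in $E$;*
* *(e) $\nabla L^{-1/2}$ is of weak type $(p,p)$.*

*(ii) The following are equivalent, with $f$ ranging over $C_c^\infty$:*

* *(a) $(H_{1,p})$ holds;*
* *(b) $\sup_{t>0}\|\sqrt t\,LS_tf\|_p\lesssim\|\nabla f\|_p$;*
* *(c) $\|L^{1/2}f\|_{p,\infty}\lesssim\|\nabla f\|_p$.*

Part (i) answers the question in [A, §4.1].

**Corollary 3.** *The kernel of $S_t$ satisfies a Gaussian upper bound if and only if $(S_t)$ is uniformly bounded on $L^1$ and $L^\infty$. This holds if and only if both $\nabla L^{-1/2}$ and $\nabla(L^*)^{-1/2}$ are of weak type $(1,1)$.*

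The number $r_-$ cannot be replaced by the lower limit in (K3).

**Theorem 4.** *We have $r_-\le\max(1,(p_-)_*)$ and $\frac1{r_-}\le\frac2{p_-}-\frac12$. For every $n\ge5$ there is an operator with $r_-(L)=1<(p_-(L))_*$.*

Restricted weak type of the Riesz transform at $q_\pm$, and the weak form of $(RR_p)$ at $p_+$, are not decided here.

The proofs have three main ingredients.

1. Section 3 removes the loss of exponent by adapting Grigor'yan's iteration [Gr].
2. Section 4 recovers semigroup bounds from a bound on the single operator $L^{1/2}$. It combines a quantitative antilocality property with an induction on scales. The moment argument in Lemma 4.1 is borrowed from the fractional Calderón problem [FGKU].
3. Section 5 proves a version of Shneiberg's stability theorem [Sn] in which a weak type lower bound is enough. For the usual stability theory, see [AKM].

## 2. Preliminaries

Put $D_tf=(S_tf,\sqrt t\,\nabla S_tf,tLS_tf)$. The Gaffney estimates [A, §3.3] state that
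$$\|D_tf\|_{L^2(F)}\le Ce^{-c\,d(E,F)^2/t}\|f\|_2\qquad(\operatorname{supp}f\subset E).\tag{2.1}$$
For $f\in L^2$ we have $S_tf\to0$ as $t\to\infty$, and
$$\tfrac d{dt}\|S_tf\|_2^2\le-2\lambda\|\nabla S_tf\|_2^2.\tag{2.2}$$

**Scaling.** Replacing $A(x)$ by $A(z+rx)$ changes neither $\lambda,\Lambda$ nor the constants in the conditions of Theorems 1 and 2. An estimate derived from one of these conditions at unit scale therefore holds, suitably rescaled, at every scale and position.

Fix $N=n+1$, and let $H^s$ denote the $L^2$ Sobolev spaces. By Sobolev embedding and duality,
$$\|h\|_{H^{-N}}\lesssim\|h\|_q,\qquad\|\operatorname{div}F\|_{H^{-N}}\lesssim\|F\|_q\qquad(1\le q\le2).\tag{2.3}$$
We also use the interpolation inequality
$$\|u\|_2^{N+1}\le\|u\|_{H^1}^N\|u\|_{H^{-N}}.\tag{2.4}$$

**Lemma 2.1** (Nash's argument). *If $v\in L^2$ and $\|S_tv\|_{H^{-N}}\le M$ for $0<t\le1$, then $\|S_1v\|_2\le CM$.*

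*Proof.* Let $M=1$ and $y(t)=\|S_tv\|_2^2$. By (2.2) and (2.4), $y'\le-2\lambda(y^{1+1/N}-y)$. If $y(1)\ge2^N$, then $y\ge2^N$ on $(0,1]$, so $y'\le-\lambda y^{1+1/N}$ there. This gives $y(1)\le(N/\lambda)^N$. ∎

**Lemma 2.2.** *Let $1\le p<2$. If $\|LS_2f\|_2\le C\|f\|_p$ holds uniformly for $L$ and its rescalings, then $(H_{0,p})$ holds.*

*Proof.* By scaling, $\|LS_sf\|_2\lesssim s^{-1-\gamma/2}\|f\|_p$. Now use $S_tf=\int_t^\infty LS_sf\,ds$. ∎

Let $\Gamma=n^{-1/2}\mathbb Z^n$ and $B_z=B(z,1)$. Fix a partition of unity $\chi_z=\chi(\cdot-z)$, $z\in\Gamma$, with $\chi\in C_c^\infty(B(0,1))$. Hölder's inequality on each ball and Young's inequality on $\Gamma$ give, for $T\ge1$ and $1\le p\le2$,
$$\|u_z\|_{L^2(B_w)}\le a_ze^{-c|z-w|^2/T}\ \ (z,w\in\Gamma)\quad\Longrightarrow\quad\Big\|\sum_zu_z\Big\|_p\le CT^{n/2}\|a\|_{\ell^p}.\tag{2.5}$$

Finally, for $k\ge1$ put
$$\kappa_k(t)=\pi^{-1/2}\sum_{j=0}^k(-1)^j\binom kj(t-j)^{-1/2}\mathbf 1_{t>j}.$$
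This function is locally integrable on $[0,\infty)$ and is $O(t^{-k-1/2})$ at infinity. By (1.1), for $f\in H^1$,
$$\nabla L^{-1/2}(I-S_1)^kf=\int_0^\infty\kappa_k(t)\nabla S_tf\,dt,\qquad L^{1/2}(I-S_1)^kf=\int_0^\infty\kappa_k(t)LS_tf\,dt.\tag{2.6}$$

## 3. Off-diagonal estimates without loss

For a closed set $E$, let $E^\rho=\{x:d(x,E)\ge\rho\}$.

**Lemma 3.1.** *Let $a\ge0$ and let $f\in L^2$ be supported in $E$. Suppose that $\|S_tf\|_2\le Mt^{-a}$ for $0<t\le1$. Then*
$$\|D_tf\|_{L^2(E^\rho)}\le CM\min(t,1)^{-a}e^{-c\rho^2/t}\qquad(t>0,\ \rho\ge0).$$
*The constants depend only on $a,n,\lambda,\Lambda$.*

*Proof.* Put $w(t)=M\min(t,1)^{-a}$. By contractivity, $\|S_tf\|_2\le w(t)$ for all $t>0$. We first bound $S_tf$, and may assume $\rho^2\ge t$. Let
$$t_k=16^{-k}t,\qquad\rho_k=\tfrac\rho2(1+2^{-k}),\qquad I_k=\|S_{t_k}f\|_{L^2(E^{\rho_k})}.$$
Write $S_{t_k}f=S_{t_k-t_{k+1}}S_{t_{k+1}}f$, and split $S_{t_{k+1}}f$ into its parts on and off $E^{\rho_{k+1}}$. Use contractivity for the first part and (2.1) for the second. Since $\rho_k-\rho_{k+1}=2^{-k-2}\rho$,
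$$I_k\le I_{k+1}+C\,16^{a(k+1)}w(t)\,e^{-c4^{k-2}\rho^2/t}.$$
Because $f$ vanishes on $E^{\rho_k}$, we have $I_k\le\|S_{t_k}f-f\|_2\to0$. Summing over $k$ gives $I_0\le Cw(t)e^{-c'\rho^2/t}$.

For $D_tf$, use $|D_tf|\le2|D_{t/2}S_{t/2}f|$, split $S_{t/2}f$ on and off $E^{\rho/2}$, and apply (2.1). ∎

**Proposition 3.2.** *In Theorem 2, conditions (i)(a)–(d) are equivalent, and so are (ii)(a) and (ii)(b). Moreover, $(H_{m,p})$ implies $(H_{m,q})$ for $p<q<2$.*

*Proof.* Assume $(H_{m,p})$. Apply Lemma 3.1 to each $\chi_zf$, with $M=C\|\chi_zf\|_{W^{m,p}}$, and sum by (2.5). We obtain
$$\|D_1f\|_p\lesssim\|f\|_{W^{m,p}},\qquad\|S_1f\|_2\lesssim\Big(\sum_z\|\chi_zf\|_{W^{m,p}}^2\Big)^{1/2}\lesssim\|f\|_{W^{m,q}}.\tag{3.1}$$
The second estimate and scaling give $(H_{m,q})$.

*Part (i).* By (3.1) and scaling, (a) implies (b) and (c). By Lemma 3.1 and scaling, (a) implies (d). Clearly (d) implies (a).

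Condition (b) implies (a) by (2.3) and Lemma 2.1. Under (c), estimate (2.3) gives $\|LS_tf\|_{H^{-N}}\lesssim\|f\|_p$ for $1\le t\le2$. Lemma 2.1 with $v=LS_1f$, followed by Lemma 2.2, gives (a).

*Part (ii).* Assume (a). Let $f_0=f*\varphi$, where $\varphi\in C_c^\infty(B(0,1))$ has integral one. Then $\|f-f_0\|_{W^{1,p}}\lesssim\|\nabla f\|_p$, so (3.1) controls $LS_1(f-f_0)$. Next,
$$LS_1f_0=\sum_z(\nabla S_1^*)^*(\chi_zA\nabla f_0),\qquad\|\chi_zA\nabla f_0\|_2\lesssim\|\nabla f\|_{L^p(2B_z)}.$$
By (2.1) for $L^*$ and (2.5), $\|LS_1f_0\|_p\lesssim\|\nabla f\|_p$. Scaling gives (b).

Assume (b). If $\gamma\le1$, then $W^{1,p}\subset L^2$ and (a) holds for every $L$. If $\gamma>1$, Lemma 2.1 and scaling give $\|LS_sf\|_2\lesssim s^{-(1+\gamma)/2}\|\nabla f\|_p$. Integrating over $s>t$ gives (a). ∎

## 4. From the square root to the semigroup

Let $O_\rho=\{|x|>\rho\}$. Fix a smooth real function $\zeta$ with $\zeta=0$ on $B(0,5/2)$ and $\zeta=1$ on $O_3$. Define
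$$[f]=\sup_{0<t\le1}t^n\|S_tf\|_2.$$

Let $f\in C_c^\infty(B(0,1))$ and $u(t)=S_tf$. By Lemma 3.1,
$$\|u(t)\|_{H^1(O_2)}+\|u'(t)\|_{L^2(O_2)}\le C[f]e^{-c/t}\qquad(t>0).\tag{4.1}$$
Hence the functions
$$v_k=\int_0^\infty u(t)|_{O_2}\,t^{-k-3/2}\,dt\qquad(k=0,1,2,\dots)$$
satisfy $\|v_k\|_{H^1(O_2)}\le C_k[f]$. Integrating by parts in (1.1) gives
$$L^{1/2}f=-\frac{v_0}{2\sqrt\pi}\quad\text{on }O_2.\tag{4.2}$$
Integrating the heat equation against $t^{-k-3/2}$ gives
$$\langle A\nabla v_k,\nabla\phi\rangle=-(k+\tfrac32)\langle v_{k+1},\phi\rangle\tag{4.3}$$
for every $\phi\in H^1$ that vanishes on $B(0,3)$.

**Lemma 4.1** (quantitative antilocality). *There are $C,c_0>0$, depending only on $n,\lambda,\Lambda$, with the following property. For every $T\ge1$ there is $\eta=\eta(T,n,\lambda,\Lambda)>0$ such that*
$$f\in C_c^\infty(B(0,1)),\quad[f]\le1,\quad\|\zeta L^{1/2}f\|_{H^{-N}}\le\eta\qquad\Longrightarrow\qquad\|S_Tf\|_2\le Ce^{-c_0T}.$$

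*Proof.* **Step 1.** Take any sequence of operators $L_j$ with constants $\lambda,\Lambda$, and functions $f_j\in C_c^\infty(B(0,1))$. Suppose that $[f_j]\le1$, computed with $L_j$, and that $\|\zeta L_j^{1/2}f_j\|_{H^{-N}}\to0$. We claim that
$$\sup_{1\le t\le T}\|e^{-tL_j}f_j\|_{L^2(O_4)}\to0.\tag{4.4}$$

We first show that, for each fixed $k$, the corresponding functions $v_k$ tend to zero in $L^2(O_\rho)$ for every $\rho>3$. We suppress the index $j$. For $k=0$ this follows from (4.2) and (2.4), applied to $\zeta v_0$.

Suppose it holds for $k$. Let $3<\rho'<\rho$, and let $\xi$ be a real Lipschitz cut-off supported in $O_{\rho'}$ and equal to $1$ on $O_\rho$. Taking $\phi=\xi^2v_k$ in (4.3) gives
$$\|\xi\nabla v_k\|_2^2\lesssim\|v_k\|_{L^2(O_{\rho'})}\big(\|\nabla v_k\|_{L^2(O_2)}+\|v_{k+1}\|_{L^2(O_2)}\big)\to0.$$
Thus $\nabla v_k\to0$ in $L^2(O_\rho)$ for every $\rho>3$. Taking $\phi=\xi^2v_{k+1}$ now gives
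$$\|\xi v_{k+1}\|_2^2\lesssim\|\nabla v_k\|_{L^2(O_{\rho'})}\|v_{k+1}\|_{H^1(O_2)}\to0.$$
This completes the induction.

Suppose that (4.4) fails. Along a subsequence, there are $t_j\in[1,T]$ and unit vectors $g_j\in L^2(O_4)$ such that $h_j(t)=\langle e^{-tL_j}f_j,g_j\rangle$ satisfies $\inf_j|h_j(t_j)|>0$. By (4.1), $|h_j|+|h_j'|\le Ce^{-c/t}$. So a further subsequence converges locally uniformly on $(0,\infty)$ to a continuous $h\not\equiv0$ with $|h|\le Ce^{-c/t}$. By the induction above and dominated convergence,
$$\int_0^\infty h(t)\,t^{-k-3/2}\,dt=0\qquad(k\ge0).$$

The substitution $\sigma=1/t$ shows that all moments of $\sigma^{-1/2}h(1/\sigma)\mathbf 1_{\sigma>0}$ vanish. This function is bounded by $C\sigma^{-1/2}e^{-c\sigma}$, so its Fourier transform is analytic in a strip about the real axis. All derivatives of the transform vanish at $0$. Hence $h\equiv0$, a contradiction.

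**Step 2.** Apply Poincaré's inequality to $\phi u$, where $\phi\in C_c^\infty(B(0,5))$ equals $1$ on $B(0,4)$. It gives
$$\|u\|_2^2\le C\|\nabla u\|_2^2+C\|u\|_{L^2(O_4)}^2\qquad(u\in H^1).$$
By (2.2), there is $c_0=c_0(n,\lambda)>0$ such that $y(t)=\|S_tf\|_2^2$ satisfies
$$y'\le-2c_0y+2\lambda\|S_tf\|_{L^2(O_4)}^2.$$
By Step 1, we can choose $\eta$ so small that $\|S_tf\|_{L^2(O_4)}\le e^{-c_0T}$ for $1\le t\le T$. Since $y(1)\le1$, it follows that $y(T)\le Ce^{-2c_0T}$. ∎

**Proposition 4.2.** *Let $1\le p<2$, and let $f$ range over $C_c^\infty$.*

1. *If $\|(L^*)^{1/2}f\|_{p'}\lesssim\|\nabla f\|_{p'}$, then $(H_{0,p})$ holds.*
2. *If $\|\nabla L^{-1/2}f\|_{p,\infty}\lesssim\|f\|_p$, then $(H_{0,p})$ holds.*
3. *If $\|L^{1/2}f\|_{p,\infty}\lesssim\|\nabla f\|_p$, then $(H_{1,p})$ holds.*

*Proof.* Let $m=0$ in cases 1 and 2, and $m=1$ in case 3.

**Step 1: a local estimate.** We show that for every $\eta>0$,
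$$\|\zeta L^{1/2}f\|_{H^{-N}}\le\eta[f]+C_\eta\|f\|_{W^{m,p}}\qquad(f\in C_c^\infty(B(0,1))).\tag{4.5}$$
The constant $C_\eta$ will be the same for all translates and rescalings of $L$.

In case 1, for $\phi\in C_c^\infty$,
$$|\langle\zeta L^{1/2}f,\phi\rangle|=|\langle f,(L^*)^{1/2}(\zeta\phi)\rangle|\lesssim\|f\|_p\|\nabla(\zeta\phi)\|_{p'}\lesssim\|f\|_p\|\phi\|_{H^N}.$$

For the other cases, fix $q\in(p,2)$. For every $\varepsilon>0$ we have the interpolation inequality
$$\|F\|_{L^q(O_2)}\le\varepsilon\|F\|_{L^2(O_2)}+C_\varepsilon\|F\|_{p,\infty}.\tag{4.6}$$
In case 3, take $F=L^{1/2}f$. By (4.2), $\|F\|_{L^2(O_2)}\lesssim[f]$. So (4.6) and (2.3) give (4.5).

In case 2, take $F=\nabla L^{-1/2}f$. By (2.6),
$$F=\nabla L^{-1/2}S_1f+\int_0^\infty\kappa_1(t)\nabla S_tf\,dt.$$
The Kato estimate and (4.1) give $\|F\|_{L^2(O_2)}\lesssim[f]$. Since $L^{1/2}f=-\operatorname{div}(AF)$, we also have $\|\zeta L^{1/2}f\|_{H^{-N}}\lesssim\|F\|_{L^q(O_2)}$. So (4.6) again gives (4.5).

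**Step 2: summation.** Let $T\ge1$, to be chosen below. Take $\eta$ from Lemma 4.1 and put $D=C_\eta/\eta$. For $f\in C_c^\infty$, set
$$f_z=\chi_zf,\qquad M_z=[f_z]+D\|f_z\|_{W^{m,p}}.$$
By (4.5), Lemma 4.1 applies after translation to $f_z/M_z$ whenever $f_z\neq0$. Together with Lemma 3.1, it gives
$$\|S_Tf_z\|_2\le CM_ze^{-c_0T},\qquad\|S_Tf_z\|_{L^2(B_w)}\le CM_ze^{-c|z-w|^2/T}.$$
Take the geometric mean of these bounds and use (2.5):
$$\|S_Tf\|_2\le CT^{n/2}e^{-c_0T/2}\Big(\sum_zM_z^2\Big)^{1/2}.\tag{4.7}$$
Here $C$ is independent of $T$.

**Step 3: induction on scales.** For $\delta>0$, define
$$\mathcal N_t(f)=t^{-\gamma/2}\big(\|f\|_p+m\sqrt t\,\|\nabla f\|_p+\delta\|f\|_2\big),\qquad\Phi(\tau)=\sup_{0<t\le\tau}\ \sup_{0\ne f\in C_c^\infty}\frac{\|S_tf\|_2}{\mathcal N_t(f)}.$$
The function $\Phi$ is nondecreasing, and $\Phi(\tau)\le\tau^{\gamma/2}/\delta<\infty$.

Since $\gamma/2\le n$, we have $[f_z]\le\Phi(1)\mathcal N_1(f_z)$. Hence $M_z\le(\Phi(1)+D)\mathcal N_1(f_z)$. Since $p\le2$,
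$$\Big(\sum_z\mathcal N_1(f_z)^2\Big)^{1/2}\le C\mathcal N_1(f)\le CT^{\gamma/2}\mathcal N_T(f).$$
Insert this in (4.7), and fix $T$ so large that $CT^{(n+\gamma)/2}e^{-c_0T/2}\le\frac12$. We obtain
$$\|S_Tf\|_2\le\tfrac12(\Phi(1)+D)\,\mathcal N_T(f).$$

Rescaling changes $\delta$, but $T$ and $D$ do not depend on $\delta$. Therefore
$$\|S_{Tt}f\|_2\le\tfrac12(\Phi(t)+D)\,\mathcal N_{Tt}(f)\qquad(t>0).$$
It follows that
$$\Phi(\tau)\le\Phi(T\tau)\le\tfrac12(\Phi(\tau)+D).$$
Since $\Phi(\tau)$ is finite, $\Phi(\tau)\le D$ for all $\tau$ and $\delta$. Letting $\delta\to0$ gives $(H_{m,p})$. ∎

## 5. Weak type lower bounds improve themselves

Let $X$ be a vector space with two seminorms $|\cdot|_0,|\cdot|_1$ taking values in $[0,\infty]$. Put
$$K(t,x)=\inf_{x=u+v}\big(|u|_0+t|v|_1\big),\qquad\|x\|_{\theta,r}=\big\|\big(2^{-j\theta}K(2^j,x)\big)_{j\in\mathbb Z}\big\|_{\ell^r}.$$

**Lemma 5.1.** *Let $X,Y$ be two such spaces, and let $P:X\to Y$ be linear with $|Px|_i\le C|x|_i$ for $i=0,1$. Let $0<\theta<1$ and $1\le r\le s\le\infty$, with $(r,s)\ne(1,\infty)$. Suppose that*
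$$\|x\|_{\theta,s}\le C\|Px\|_{\theta,r}\qquad(x\in X).\tag{5.1}$$
*Then there is $\varepsilon>0$ such that, for $|\vartheta-\theta|<\varepsilon$ and $1\le q\le\infty$,*
$$\|x\|_{\vartheta,q}\lesssim\|Px\|_{\vartheta,q}\qquad\text{whenever }\|Px\|_{\theta,r}<\infty.$$

*Proof.* Let $a_j=2^{-j\theta}K(2^j,x)$ and $b_j=2^{-j\theta}K(2^j,Px)$. Then $b_j\lesssim a_j$, and $(a_j)$ is bounded by (5.1). If one $b_j$ vanishes, then all $b_j$ and all $a_j$ vanish. So we may assume that they are all positive. Choose decompositions $x=u_j+v_j$ and $Px=u_j'+v_j'$ with
$$|u_j|_0+2^j|v_j|_1\le2^{1+j\theta}a_j,\qquad|u_j'|_0+2^j|v_j'|_1\le2^{1+j\theta}b_j.$$

Say that $w$ has *size $c$ at level $j$* if $\max(|w|_0,2^j|w|_1)\le2^{j\theta}c$. In that case
$$2^{-i\theta}K(2^i,w)\le c\,2^{-\mu|i-j|},\qquad\mu=\min(\theta,1-\theta).$$
So if $w_j$ has size $c_j$ at level $j$, every finite sum satisfies $\|\sum w_j\|_{\theta,r}\lesssim\|c\|_{\ell^r}$.

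At level $j$, the element
$$d_j=Pu_j-u_j'=v_j'-Pv_j$$
has size $Ca_j$, and $u_{j+1}'-u_j'=v_j'-v_{j+1}'$ has size $C(b_j+b_{j+1})$.

Fix an integer $J\ge1$. The constants in the next estimates do not depend on $J$. For $k\in\mathbb Z$, put
$$\sigma_k=\|a\|_{\ell^s(|j-k|\le J)},\qquad\beta_k=\sum_{|j-k|\le2J}b_j,\qquad x_k=\frac1J\sum_{l=J+1}^{2J}(u_{k+l}-u_{k-l}).$$
Substitute $Pu_j=u_j'+d_j$, and telescope the differences $u'_{k+l}-u'_{k-l}$. With Hölder's inequality, this gives
$$\|Px_k\|_{\theta,r}\le C\beta_k+\frac CJ\|a\|_{\ell^r(|j-k|\le2J)}\le C\beta_k+CJ^{\frac1r-\frac1s-1}(\sigma_{k-J}+\sigma_{k+J}).$$

On the other hand, $x-x_k=J^{-1}\sum_l(v_{k+l}+u_{k-l})$. Thus, for $|i-k|\le J$,
$$2^{-i\theta}K(2^i,x-x_k)\le\frac2J\sum_{J<|j-k|\le2J}2^{-\mu|i-j|}a_j.$$
The $\ell^s$ norm in $i$ of the right side is at most $CJ^{-1}(\sigma_{k-J}+\sigma_{k+J})$. Applying (5.1) to $x_k$, we conclude that
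$$\sigma_k\le C\beta_k+CJ^{\frac1r-\frac1s-1}(\sigma_{k-J}+\sigma_{k+J}).$$

The exponent of $J$ is negative because $(r,s)\ne(1,\infty)$. Fix $J$ so that the last coefficient is at most $1/4$. Since $(\sigma_k)$ is bounded, iteration gives
$$a_k\le\sigma_k\le C\sum_{\nu\ge0}2^{-\nu}\sum_{|j-k|\le(\nu+2)J}b_j\le C\sum_j2^{-|j-k|/J}b_j.$$
Multiply by $2^{k(\theta-\vartheta)}$ and apply Young's inequality. This proves the lemma for $|\vartheta-\theta|<1/J$. ∎

**Proposition 5.2.** *Let $1<p<\infty$ and $(r,s)\ne(1,\infty)$. If $\|\nabla L^{-1/2}f\|_{p,s}\lesssim\|f\|_{p,r}$ for $f\in L^2\cap L^{p,r}$, then $q_-<p<q_+$.*

*Proof.* Decreasing $r$ if necessary, we may assume $r\le s$. Interpolation with $L^2$ and (K2) show that $q_-\le p\le q_+$. By (K1), we can choose $p_0<p<p_1$ inside the interval in (K3).

The operator $P=L^{1/2}(-\Delta)^{-1/2}$ is an isomorphism of $L^2$, and by (K3) it is bounded in the $L^{p_0}$ and $L^{p_1}$ norms. Its inverse is $R^*\nabla L^{-1/2}$, where $R=\nabla(-\Delta)^{-1/2}$ is the classical Riesz transform. The hypothesis therefore gives $\|x\|_{p,s}\lesssim\|Px\|_{p,r}$ for all $x\in L^2$.

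Apply Lemma 5.1 with $X=Y=L^2$ and $|\cdot|_i=\|\cdot\|_{p_i}$. The norms $\|\cdot\|_{\vartheta,q}$ are equivalent to the usual Lorentz norms, because almost optimal decompositions are truncations and so stay in $L^2$. We obtain $\|P^{-1}f\|_q\lesssim\|f\|_q$ for $f\in C_c^\infty$ and all $q$ near $p$. Since $\nabla L^{-1/2}=RP^{-1}$, the conclusion follows from (K2). ∎

## 6. From $(H_{1,p})$ to the reverse inequality

**Proposition 6.1.** *Let $1\le p<2$ and assume $(H_{1,p})$. Then*
$$\|L^{1/2}f\|_{p,\infty}\lesssim\|\nabla f\|_p\qquad(f\in H^1).\tag{6.1}$$
*If $p>1$, then $(RR_q)$ holds for all $q$ in a neighbourhood of $p$.*

*Proof.* Let $f\in H^1$ with $\|\nabla f\|_p=1$, and let $\alpha>0$. Auscher's Calderón–Zygmund decomposition for Sobolev functions ([A, §9] and [A2]) gives $f=g+\sum b_i$. Each $b_i$ is supported in a cube $Q_i$, the cubes have bounded overlap, and
$$\|\nabla g\|_\infty\lesssim\alpha,\qquad\|\nabla b_i\|_p\lesssim\alpha|Q_i|^{1/p},\qquad\sum|Q_i|\lesssim\alpha^{-p}.$$
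In particular, $\|\nabla g\|_p\lesssim1$ and $\|\nabla g\|_2^2\lesssim\alpha^{2-p}$.

Let $B_i$ be the ball circumscribed about $Q_i$, and let $r_i$ be its radius. In the construction, $b_i=(f-c_i)\mathcal X_i$, where $|\mathcal X_i|+r_i|\nabla\mathcal X_i|\lesssim1$ and $c_i$ is within $C\alpha r_i$ of the mean of $f$ on $Q_i$. Poincaré's inequality gives
$$r_i^{-1}\|b_i\|_2+\|\nabla b_i\|_2\lesssim\|\nabla f\|_{L^2(Q_i)}+\alpha|Q_i|^{1/2}.$$
The radii are bounded, so $\sum b_i$ converges in $H^1$.

Put
$$h_i=(I-S_{r_i^2})^nb_i,\qquad e_i=b_i-h_i,\qquad\Psi_i=|\nabla e_i|+r_i^{-1}|e_i|.$$
Let $C_0(B)=2B$ and $C_j(B)=2^{j+1}B\setminus2^jB$ for $j\ge1$. We claim that
$$\|\Psi_i\|_{L^2(C_j(B_i))}\lesssim\alpha|Q_i|^{1/2}e^{-c4^j},\qquad\|L^{1/2}h_i\|_{L^1(\mathbb R^n\setminus2B_i)}\lesssim\alpha|Q_i|.\tag{6.2}$$

By scaling, assume that $B_i$ is the unit ball. Then $\|b_i\|_{W^{1,p}}\lesssim\alpha$ by Poincaré's inequality. By $(H_{1,p})$, Lemma 3.1 applies to $b_i$ with $M=C\alpha$ and $a=\gamma/2$. The first estimate follows, since $e_i$ is a linear combination of $S_1b_i,\dots,S_nb_i$. Summing over annuli, the same lemma gives
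$$\|LS_tb_i\|_{L^1(O_2)}\lesssim\alpha\,t^{-1}\min(t,1)^{-\gamma/2}\sum_{j\ge1}2^{jn/2}e^{-c4^j/t}\lesssim\alpha(1+t)^{n/4-1}.$$
This is integrable against $|\kappa_n|$, so (2.6) gives the second estimate in (6.2).

We sum the $e_i$ by the duality argument of [HM]. Let $\mathcal M$ be the Hardy–Littlewood maximal operator. For $u\in L^2$, (6.2) gives
$$\int\Psi_i|u|\lesssim\alpha\int_{Q_i}\mathcal M(|u|^2)^{1/2}.$$
Bounded overlap and Kolmogorov's inequality then give, for every set $I$ of indices,
$$\Big\|\sum_{i\in I}\Psi_i\Big\|_2\lesssim\alpha\Big(\sum_{i\in I}|Q_i|\Big)^{1/2}.$$
Thus $G=g+\sum e_i$ and $h=\sum h_i$ converge in $H^1$, and $f=G+h$. By the Kato estimate,
$$\|\nabla G\|_2+\|L^{1/2}G\|_2\lesssim\alpha^{1-p/2},\qquad\|L^{1/2}h\|_{L^1(\mathbb R^n\setminus\bigcup2B_i)}\lesssim\alpha^{1-p}.\tag{6.3}$$
Since $|\bigcup2B_i|\lesssim\alpha^{-p}$, Chebyshev's inequality proves (6.1).

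Now let $p>1$. By (6.2) and Hölder's inequality,
$$\|\nabla h_i\|_p\lesssim\alpha|Q_i|^{1/p},\qquad\|\nabla h_i\|_1\lesssim\alpha|Q_i|.$$
Applying (6.1) to $h_i$ gives
$$\|L^{1/2}h_i\|_{L^1(2B_i)}\lesssim|Q_i|^{1-1/p}\|L^{1/2}h_i\|_{p,\infty}\lesssim\alpha|Q_i|.$$
Together with (6.2), this yields
$$\|\nabla h\|_1+\|L^{1/2}h\|_1\lesssim\alpha^{1-p}.\tag{6.4}$$

Equip $X=H^1$ with the seminorms
$$|f|_0=\|\nabla f\|_1+\|L^{1/2}f\|_1,\qquad|f|_1=\|\nabla f\|_2+\|L^{1/2}f\|_2.$$
Equip $Y=L^2(\mathbb R^n;\mathbb C^n)$ with the $L^1$ and $L^2$ norms, and let $P=\nabla$. Taking $\alpha=t^{-2/p}$ in (6.3) and (6.4) gives $K(t,f)\lesssim t^\theta$, where $\theta=2-2/p\in(0,1)$. By homogeneity,
$$\|f\|_{\theta,\infty}\lesssim\|\nabla f\|_p\simeq\|Pf\|_{\theta,p}\qquad(f\in X).$$
Lemma 5.1 applies with $(r,s)=(p,\infty)$. For $f\in C_c^\infty$, $q$ near $p$ and $\vartheta=2-2/q$, it gives
$$\|L^{1/2}f\|_q\lesssim\|f\|_{\vartheta,q}\lesssim\|\nabla f\|_q.\qquad∎$$

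## 7. The endpoint $q_+$

**Proposition 7.1.** *Let $2<p<\infty$. If $\|S_t^*\operatorname{div}F\|_2\lesssim t^{-(1+\gamma)/2}\|F\|_{p'}$ for $t>0$ and $F\in C_c^\infty$, then $p<q_+$.*

*Proof.* By (K1), we may assume $n\ge2$. Let $u\in H^1(B(0,4))$ be a weak solution of $Lu=0$ with mean zero. Let $F\in C_c^\infty(B(0,1);\mathbb C^n)$ and $w(t)=S_t^*\operatorname{div}F$. By Lemma 3.1 for $L^*$,
$$\|w(1)\|_2+\sup_{0<t\le1}\|w(t)\|_{H^1(O_2)}\lesssim\|F\|_{p'}.$$
Take a real $\phi\in C_c^\infty(B(0,4))$ equal to $1$ on $B(0,3)$. Testing $Lu=0$ against $\phi w$ gives
$$\tfrac d{dt}\langle\phi u,w\rangle=-\langle A\nabla(\phi u),\nabla w\rangle=\langle A\nabla u,w\nabla\phi\rangle-\langle uA\nabla\phi,\nabla w\rangle.$$
Integrate over $0<t<1$ and use Poincaré's inequality. We get $|\langle\nabla u,F\rangle|\lesssim\|\nabla u\|_{L^2(B(0,4))}\|F\|_{p'}$. By duality and scaling,
$$\Big(\frac1{|B|}\int_B|\nabla u|^p\Big)^{1/p}\lesssim\Big(\frac1{|4B|}\int_{4B}|\nabla u|^2\Big)^{1/2}$$
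for every ball $B$ and every solution in $4B$. By Gehring's lemma [Gi, Ch. V], the same holds for some exponent $p_1>p$, with $16B$ in place of $4B$.

We now use Shen's theorem [Sh, Theorem 3.1] in the following form. Let $\mathcal T$ be bounded on $L^2$, and suppose that for every ball $B$,
$$\Big(\frac1{|B|}\int_B|\mathcal TF|^{p_1}\Big)^{1/p_1}\lesssim\Big(\frac1{|16B|}\int_{16B}|\mathcal TF|^2\Big)^{1/2}$$
whenever $F$ is bounded, compactly supported and vanishes on $17B$. Then $\mathcal T$ is bounded on $L^q$ for $2<q<p_1$.

This applies to $\mathcal T=\nabla L^{-1}\operatorname{div}$ with $q=p$. By (K2), $p<q_+$. ∎

## 8. Proofs of the main results

**Proof of Theorem 2.** Part (i) follows from Proposition 3.2, (K5) and Proposition 4.2(2). Part (ii) follows from Propositions 3.2, 6.1 and 4.2(3). ∎

**Proof of Corollary 3.** Gaussian bounds imply uniform $L^1$ and $L^\infty$ bounds. Conversely, assume these bounds. By Theorem 2, both $S_t$ and $S_t^*$ satisfy (i)(d) with $p=1$. Write $S_t=S_{t/2}S_{t/2}$, and split $S_{t/2}f$ at distance $d(E,F)/2$ from $E$. This gives
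$$\|S_tf\|_{L^\infty(F)}\le Ct^{-n/2}e^{-c\,d(E,F)^2/t}\|f\|_1\qquad(\operatorname{supp}f\subset E),$$
which is the Gaussian kernel bound. The last equivalence is Theorem 2(i) for $L$ and $L^*$. ∎

**Proof of Theorem 1.** All the conditions hold for $p=2$. By Theorem 2(i) and Proposition 5.2 with $(r,s)=(p,\infty)$,
$$(H_{0,p})\iff p>p_-(L)\qquad(1<p<2).\tag{8.1}$$
Also, $S_s(I+L)^{-1}=\int_s^\infty e^{s-t}S_t\,dt$ for $s\ge0$. The Cauchy–Schwarz inequality therefore gives
$$|L^{1/2}S_s(I+L)^{-1}f|\le g_Lf,\qquad|\nabla S_s(I+L)^{-1}f|\le G_Lf.\tag{8.2}$$

*Part (iii).* The conditions hold in $(p_-,p_+)$ by definition and (K4). Conversely, boundedness of the calculus implies that of the semigroup. Boundedness of the semigroup implies $p\in(p_-,p_+)$ by Theorem 2 and (8.1), applied to $L^*$ and $p'$ if $p>2$.

Suppose that $g_L$ is bounded on $L^p$. By (8.2), the operators $S_sL^{1/2}(I+L)^{-1}$ are uniformly bounded on $L^p$. This property passes to adjoints, so we may assume $p<2$. Lemma 2.1 gives
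$$\|S_1L^{1/2}(I+L)^{-1}f\|_2\lesssim\|f\|_p.$$
Applying the $L^2$ bounded operator $L^{1/2}(I+L)S_1$ gives $\|LS_2f\|_2\lesssim\|f\|_p$. Lemma 2.2 and (8.1) give $p>p_-$.

*Part (ii).* The conditions hold in $(q_-,q_+)$ by definition, (K2) and (K4). The Lorentz bound implies $p\in(q_-,q_+)$ by Proposition 5.2.

Let $p<2$. The gradient bound implies $p>p_-=q_-$ by Theorem 2 and (8.1). If $G_L$ is bounded, then (8.2) and (2.3) give $\|S_sL(I+L)^{-1}f\|_{H^{-N}}\lesssim\|f\|_p$. Apply Lemma 2.1, and then the operator $(I+L)S_1$, to get $\|LS_2f\|_2\lesssim\|f\|_p$. Again $p>p_-$.

Let $p>2$. The gradient bound gives $\|S_s^*\operatorname{div}F\|_{p'}\lesssim\|F\|_{p'}$ for $1\le s\le2$. The bound on $G_L$ gives, by (8.2), $\|S_s^*(I+L^*)^{-1}\operatorname{div}F\|_{p'}\lesssim\|F\|_{p'}$ for $s\ge0$. In either case, Lemma 2.1 leads as above to $\|S_2^*\operatorname{div}F\|_2\lesssim\|F\|_{p'}$. Scaling and Proposition 7.1 give $p<q_+$.

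*Part (i), $p<2$.* By Theorem 2(ii) and Proposition 6.1, each of the first two conditions is equivalent to $(H_{1,p})$, and the set of $p\in(1,2)$ where they hold is open. By Proposition 3.2, this set is an interval with right endpoint $2$. So it equals $(r_-,2)$.

*Part (i), $p>2$.* Suppose that $p<p_+$. Then $(RR_p)$ holds by (K3). The second condition also holds, because $LS_tf=(\nabla S_t^*)^*A\nabla f$ and $q_-(L^*)<p'<2$.

Conversely, $(RR_p)$ implies $(H_{0,p'})$ for $L^*$, by Proposition 4.2(1). The second condition implies, by duality, that $\|L^*S_t^*f\|_{H^{-N}}\lesssim\|f\|_{p'}$ for $1\le t\le2$. By Lemmas 2.1 and 2.2, this also gives $(H_{0,p'})$ for $L^*$. In both cases (8.1) yields $p'>p_-(L^*)$, that is, $p<p_+(L)$. ∎

**Proof of Theorem 4.** The first inequality follows from (K3) and Theorem 1(i).

For the second, let $r_-<p<2$. Then $S_1$ maps $W^{1,p}$ to $L^2$, and it always maps $H^{-1}$ to $L^2$. By complex interpolation of Bessel potential spaces, $S_1$ maps $L^s$ to $L^2$, where $2/s=1/p+1/2$. Scaling gives $(H_{0,s})$, so $s>p_-$. Now let $p\downarrow r_-$.

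For the example, use [HMM] to choose $L_0$ on $\mathbb R^4$ with $p_-(L_0)>5/4$. By (K1), $p_-(L_0)<4/3$, so its lower Sobolev exponent in dimension four is less than $1$. Hence $L_0$ satisfies $(H_{1,p})$ for every $p\in(1,2)$.

For $n\ge5$, let $L=L_0-\Delta_y$ on $\mathbb R^4_x\times\mathbb R^{n-4}_y$. Then $e^{-tL}=e^{-tL_0}\otimes e^{t\Delta_y}$, and this has the same norm on $L^p$ as $e^{-tL_0}$. Thus
$$p_-(L)=p_-(L_0)>\frac54\ge\frac n{n-1},$$
which means that $(p_-(L))_*>1$.

On the other hand, Young's inequality in $y$ and $(H_{1,p})$ for $L_0$ give
$$\|e^{-tL}f\|_2\lesssim t^{-\frac{n-4}2(\frac1p-\frac12)}\|e^{-tL_0}f\|_{L^p_y(L^2_x)}\lesssim t^{-\frac n2(\frac1p-\frac12)}\big(\|f\|_p+\sqrt t\,\|\nabla_xf\|_p\big)$$
for every $p\in(1,2)$. Therefore $r_-(L)=1$. ∎

## References

[A] P. Auscher, *On necessary and sufficient conditions for $L^p$-estimates of Riesz transforms associated to elliptic operators on $\mathbb R^n$ and related estimates*, Mem. Amer. Math. Soc. 186 (2007); arXiv:math/0506032.

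[A2] P. Auscher, *On the Calderón–Zygmund lemma for Sobolev functions*, arXiv:0810.5029.

[AE] P. Auscher, M. Egert, *Boundary value problems and Hardy spaces for elliptic systems with block structure*, Birkhäuser, 2023.

[AHLMT] P. Auscher, S. Hofmann, M. Lacey, A. McIntosh, Ph. Tchamitchian, *The solution of the Kato square root problem for second order elliptic operators on $\mathbb R^n$*, Ann. of Math. 156 (2002).

[AKM] I. Asekritova, N. Kruglyak, M. Mastyło, *A unified approach to compatibility theorems on invertible interpolated operators*, arXiv:2008.00449.

[Be] S. Bechtel, *$L^p$-estimates for the square root of elliptic systems with mixed boundary conditions II*, arXiv:2201.09561.

[BE] T. Böhnlein, M. Egert, *Explicit improvements for $L^p$-estimates related to elliptic systems*, arXiv:2302.09039.

[BK] S. Blunck, P. Kunstmann, *Weak type $(p,p)$ estimates for Riesz transforms*, Math. Z. 247 (2004).

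[CJKS] T. Coulhon, R. Jiang, P. Koskela, A. Sikora, *Gradient estimates for heat kernels and harmonic functions*, J. Funct. Anal. 278 (2020).

[CS] T. Coulhon, A. Sikora, *Gaussian heat kernel upper bounds via the Phragmén–Lindelöf theorem*, Proc. London Math. Soc. 96 (2008).

[FGKU] A. Feizmohammadi, T. Ghosh, K. Krupchyk, G. Uhlmann, *Fractional anisotropic Calderón problem on closed Riemannian manifolds*, arXiv:2112.03480.

[Gi] M. Giaquinta, *Multiple integrals in the calculus of variations and nonlinear elliptic systems*, Princeton University Press, 1983.

[Gr] A. Grigor'yan, *Gaussian upper bounds for the heat kernel on arbitrary manifolds*, J. Differential Geom. 45 (1997).

[HM] S. Hofmann, J. M. Martell, *$L^p$ bounds for Riesz transforms and square roots associated to second order elliptic operators*, Publ. Mat. 47 (2003).

[HMM] S. Hofmann, S. Mayboroda, A. McIntosh, *Second order elliptic operators with complex bounded measurable coefficients in $L^p$, Sobolev and Hardy spaces*, Ann. Sci. Éc. Norm. Supér. 44 (2011), 723–800.

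[Ou] E. M. Ouhabaz, *Weak type $(1,1)$ estimates for Riesz transforms of elliptic operators and magnetic Schrödinger operators*, arXiv:2610.19469.

[Sh] Z. Shen, *Bounds of Riesz transforms on $L^p$ spaces for second order elliptic operators*, Ann. Inst. Fourier 55 (2005).

[Sn] I. Ya. Shneiberg, *Spectral properties of linear operators in interpolation families of Banach spaces*, Mat. Issled. 9 (1974).
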